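\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{que*}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\sV}{\mathsf V}
\newcommand{\sH}{\mathsf H}
\newcommand{\sF}{\mathsf F}
\newcommand{\sL}{\mathsf L}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}
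\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[Picard numbers of Kummer covers]{Polynomial periodicity of Picard numbers of Kummer covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_n$ be the cover of a complex projective surface obtained by extracting $n$-th roots of finitely many fixed functions. The Betti numbers of $X_n$ are polynomial periodic in $n$, but its Picard number has been understood only in special cases, such as the Fermat surfaces. We prove that, for all $n$ coprime to a suitable integer $N$, the rational N\'eron--Severi group of $X_n$ is spanned by the curves lying over one fixed curve, and the Picard number is polynomial periodic. The excluded $n$ can be made to have arbitrarily small density. In particular, for every line arrangement, the Picard number of Hirzebruch's surface of prime exponent $\ell$ is a polynomial in $\ell$ once $\ell$ is large.
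\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective surface over $\C$, let $Y\subset X$ be a simple normal crossings divisor, and let $f_1,\dots,f_r$ be invertible regular functions on $U=X\setminus Y$. The equations $z_i^n=f_i$ define an \'etale cover $U_n\to U$ with group $\mu_n^r$. The \emph{$n$-th Kummer cover} $X_n$ is the normalization of $X$ in $U_n$. It has at worst quotient singularities. We write $\NS(X_n)$ for the subspace of $H^2(X_n,\Q)$ spanned by classes of curves, and $\rho(X_n)$ for its dimension, the Picard number.

The basic example comes from lines $l_0=0,\dots,l_r=0$ in $\mathbb P^2$. Take $f_i=l_i/l_0$, and let $X$ be the blow-up of the points lying on three or more lines. Then $X_n$ is Hirzebruch's surface of exponent $n$ \cite{Hz}. Four general lines give the Fermat surface of degree $n$.

\begin{defn}
A function of a positive integer $n$ is \emph{polynomial periodic} if, for some $m$, it agrees with a polynomial on each residue class modulo $m$.
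\end{defn}

Sarnak and Adams \cite{SA} proved that the Betti numbers of $U_n$ are polynomial periodic. Hironaka \cite{Hi1} did the same for projective covering surfaces, and Budur \cite{Bu} treated Hodge numbers. Hironaka \cite{Hi2} also studied the intersection matrices of the curves lying over a fixed configuration, which bound $\rho(X_n)$ from below. The Picard number itself is not a topological invariant, and the difficulty is to bound it from above.

\begin{que*}
Is $\rho(X_n)$ polynomial periodic? Is there a single curve in $X$ such that the components of its preimage span $\NS(X_n)$?
\end{que*}

For Fermat surfaces, the Picard number and generators were found by Shioda \cite{Sh1}, Aoki \cite{Ao} and Aoki--Shioda \cite{AS}. That case is a problem on zero-sum sequences. The character $(a_1,\dots,a_4)$ carries a divisor class exactly when the least residues of $ga_1,\dots,ga_4$ add up to $2n$ for every unit $g$, that is, when the sequence has index $2$. Ge \cite{Ge} studied this condition by Fourier analysis in his work on the index conjecture; see also \cite{LYYZ}. Other known cases, such as Delsarte surfaces \cite{Sh2} and products of Fermat curves \cite{KR}, also reduce to eigenspaces of dimension one. For towers pulled back from a curve, the question concerns Mordell--Weil ranks. Boundedness under various special hypotheses is proved in \cite{St,Fa,El,Be,Ul}, and P\'al \cite{Pa} gives general upper bounds that grow with the cover. I know of no earlier answer for an arbitrary line arrangement, even when $n$ is restricted to primes.

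We answer both parts of the question for every $X$ and $f_1,\dots,f_r$, subject to a coprimality condition on $n$.

\begin{thm}\label{main}
For every $\epsilon>0$ there are an integer $N$ with $\sum_{p\mid N}1/p<\epsilon$ and a curve $Z\subset X$ such that the following hold for all $n$ coprime to $N$.
\begin{enumerate}
\item The irreducible components of the preimage of $Z$ span $\NS(X_n)$.
\item We have $\rho(X_n)=\sum_{i:\,m_i\mid n}c_i\,n^{d_i}$, for a finite list of integers $c_i$, $d_i\ge0$, $m_i\ge1$ independent of $n$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
There is a polynomial $P$ with $\rho(X_\ell)=P(\ell)$ for all but finitely many primes $\ell$. For every prime $\ell$ there is a polynomial $P_\ell$ with $\rho(X_{\ell^j})=P_\ell(\ell^j)$ for all large $j$. For every $k$, one curve and one formula as in Theorem~\ref{main} serve for all $n$ with at most $k$ distinct prime factors.
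\end{cor}

Applied to a product of two curves, the theorem says that all homomorphisms between the Jacobians in two Kummer towers, at levels coprime to $N$, come from finitely many correspondences on the base. The question remains open for $n$ having a factor in common with $N$, and we give no estimate for $N$ or $Z$.

\section{Notation}

The plan of the proof is taken from \cite{Ge}. There, a property of a rational point $x$ of a torus forbids its unit multiples $gx$ from entering a box. An expansion in Ramanujan sums then shows that they do enter it, unless $x$ satisfies a short linear relation. For the Fermat surface, Hodge theory supplies the box. In general every eigenspace may have a nonzero $(1,1)$ part, and Hodge types forbid nothing. We obtain a forbidden box from the Frobenius at a prime $p\nmid n$. It prescribes the leading digits of $gx$ in base $p$.

Several other ideas are borrowed. Crystalline Frobenius is used to obstruct divisor classes in \cite{BO,MP}, and we use it modulo $p^2$ in the manner of \cite{DI}. Its dependence on the exponent $x$ goes back to Dwork \cite{Dw}. Lemma~\ref{mellin} uses the algebraic Mellin transform \cite{LS}, and Lemma~\ref{manin} uses a version of Manin's map \cite{Ma}.

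The \emph{order} of $x\in\Q^r$ is its order modulo $\Z^r$. Put $f^x=\prod f_i^{x_i}$, and let $L_x$ be the local system defined by $d+d\log f^x$. The cohomology $H^*(U_n,\C)$ is the sum of the $\mu_n^r$-eigenspaces $H^*(U,L_x)$ over $x\in\frac1n\Z^r/\Z^r$. We call these its \emph{$x$-parts}. We say that $x$ is \emph{$Q$-generic} if $h\cdot x\notin\Z$ for all $h\in\Z^r$ with $0<\|h\|_\infty\le Q$.

For any smooth surface $U$ with units $f_i$, let $\NS(U,L_x)$ be the $x$-part of the span of the classes of curves in $U_n$. It is spanned by the classes of the irreducible curves in $U$ on whose normalization $L_x$ is trivial. Restriction to an open subset $U'$ maps it onto $\NS(U',L_x)$, with kernel spanned by classes of removed curves. Pull-back along a finite \'etale map is injective and preserves these subspaces.

In the rest of this section and in Section~3, $X$ is smooth and projective of dimension $d\in\{1,2\}$, and $Y=\sum_sY_s$ has simple normal crossings. The $f_i$ are units on $X^\circ=X\setminus Y$ that are multiplicatively independent modulo constants, and $r\ge1$. For a vector $y$, put $y(s)=\sum_iy_i\ord_{Y_s}f_i$. Call $Y_s$ \emph{active} if this linear form is nonzero. All divisors $B=\sum B(s)Y_s$ below are supported on active components.

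For $y\in\R^r$ put $\fl y=\sum_s\fl{y(s)}Y_s$. If $y(s)\notin\Z$ for all active $s$, we call $B=\fl y$ a \emph{chamber}. The set of such $y$ giving $B$ is an open polytope, the \emph{cell} of $B$. There are finitely many cells up to translation by $\Z^r$.

For a vector $a$ with entries in the coefficient ring, let $\cK_a(B)$ be the complex $\Omega_X^\bullet(\log Y)(B)$ with differential $\nabla_a=d+\sum a_i\,d\log f_i$. Put
$$H_a(B)=\HH^d(X,\cK_a(B)),\qquad \xi_B\colon H_a(B)\to H^d(X,\cO(B)),\qquad F^1=\ker\xi_B,$$
where $\xi_B$ is projection to degree zero. The usual residue homotopy \cite[\S2]{EV} shows that
\begin{equation}\label{qis}
\cK_a(B-Y_s)\subset\cK_a(B)\ \text{ is a quasi-isomorphism if $a(s)-B(s)$ is invertible.}
\end{equation}
For $\lambda\in\Z^r$, multiplication by $f^\lambda$ gives
\begin{equation}\label{shift}
\cK_a(B+\dv f^\lambda)\cong\cK_{a-\lambda}(B).
\end{equation}
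For rational $y$ we abbreviate $H_y(\fl y)$ to $H_y$. Over $\C$ this is $H^d(X^\circ,L_y)$, and the Hodge spectral sequence of $\cK_y(\fl y)$ degenerates \cite[\S3]{EV}. Over the field $\K=\C(a_1,\dots,a_r)$, \eqref{qis} identifies all the $H_a(B)$ with one finite-dimensional space $\sH$.

The main step toward Theorem~\ref{main} is the following statement.

\begin{thm}\label{generic}
Let $U$ be a smooth complex surface with units $f_1,\dots,f_r$. There is a curve $Z\subset U$ with the following property. For infinitely many primes $p$ there is $Q$ such that $\NS(U\setminus Z,L_x)=0$ for every $Q$-generic $x$ of order prime to $p$.
\end{thm}

\section{Lemmas}

For $x$ of order $n$ and an integer $c\ge1$, put
$$\cG_c(x)=\{gx+\lambda:\ (g,n)=1,\ g\equiv1\bmod (c,n),\ \lambda\in\Z^r\}.$$
A subset of $\R^r$ is \emph{$\delta$-dense} if it meets every ball of radius $\delta$.

\begin{lem}\label{fourier}
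Given $c$ and $\delta>0$, there is $Q$ such that $\cG_c(x)$ is $\delta$-dense whenever $x$ is $Q$-generic.
\end{lem}

\begin{proof}
Choose a real trigonometric polynomial $S$ on $\R^r/\Z^r$ with mean $1$ and with $S\le1/2$ outside the ball of radius $\delta$ about $0$. A Fej\'er mean of a bump function will do. Let $D$ be its degree, and put $c'=(c,n)$.

If $0<\|h\|_\infty\le D$, then $h\cdot x$ has order greater than $Q/D$. Hence each $\theta=h\cdot x+j/c'$ has order $m>Q/(cD)$. The Ramanujan sum $\sum_{(g,n)=1}e^{2\pi ig\theta}$ has absolute value at most $\phi(n)/\phi(m)$. Detect the condition $g\equiv1\bmod c'$ by additive characters. The average of $e^{2\pi i g\,h\cdot x}$ over the $\phi(n)/\phi(c')$ admissible residues $g$ is then at most $\phi(c')\max_{m>Q/(cD)}1/\phi(m)$ in absolute value.

So for large $Q$ the average of $S(gx-y)$ exceeds $1/2$ for every $y$. Some $gx$ therefore lies within $\delta$ of $y$ modulo $\Z^r$.
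\end{proof}

\begin{lem}\label{conj}
Let $\tau\colon\sF\to\C$ be an embedding of a number field. There is $c$ with the following property. Let $\mathcal M$ be a finite-dimensional representation of $\mu_n^r$ over $\sF$, and suppose that $\mathcal M\otimes_\Q\C$ has nonzero $x$-part, where $x$ has order $n$. Then for some unit $g_0$ the space $\mathcal M\otimes_{\sF,\tau}\C$ has nonzero $y$-part for all $y\in\cG_c(g_0x)$.
\end{lem}

\begin{proof}
Every character in $\mathcal M\otimes_\Q\C$ is conjugate to one in $\mathcal M\otimes_{\sF,\tau}\C$. The latter characters are permuted by $\mathrm{Aut}(\C/\tau\sF)$. Take $c$ so that $\Q(\zeta_c)$ contains the maximal abelian subfield of $\tau\sF$.
\end{proof}

The next two lemmas concern reduction modulo $p$. Spread out all the data over a smooth finitely generated $\Z$-algebra $R\subset\C$, which we enlarge as needed before choosing $p$. We may assume that the groups $H^i(\Omega^j_X(\log Y)(B))$ are free over $R$ for all chambers $B$, since there are finitely many up to \eqref{shift}.

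Let $p$ be large, $k=\overline{\mathbb F}_p$ and $W=W(k)$, with Frobenius $\sigma$. Lifting a $k$-point of $R$ with algebraically independent coordinates gives an embedding $R\to W$. Identify the algebraic closure of $W[1/p]$ with $\C$ over $R$. For $y\in\Z_{(p)}^r$ in a cell, $H_y$ now denotes cohomology over $W$. We use three standard facts.

\begin{enumerate}
\item[(F1)] The Hodge spectral sequence has free terms and degenerates after inverting $p$, so it degenerates. Thus $H_y$ is free, its formation commutes with reduction modulo powers of $p$, and $F^1H_y$ is a direct summand.

\item[(F2)] The module $H_y$ is the logarithmic crystalline cohomology of the crystal $\mathcal L_y=(\cO(\fl y),\nabla_y)$ \cite[\S6]{Ka}. The Frobenius morphism from the pull-back of $\mathcal L_y$ to $\mathcal L_{py}$ is given, for a local logarithmic Frobenius lift $\tilde F$, by
\begin{equation}\label{frob}
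u\longmapsto \tilde F(u)\prod_i\bigl(\tilde F(f_i)/f_i^p\bigr)^{y_i}.
\end{equation}
It induces a $\sigma$-linear map $\varphi\colon H_y\to H_{py}$. Modulo $p$, Frobenius kills forms of positive degree, so $\varphi(F^1H_y)\subset pH_{py}$.

\item[(F3)] For $p\nmid n$, the cover $X_n$ has a toric resolution that is smooth and projective over $W$. Its logarithmic de Rham cohomology, with its Frobenius, has $y$-part $H_y$. The Galois group of $W[1/p]$ acts trivially on its \'etale cohomology with coefficients prime to $p$, hence on its rational N\'eron--Severi group. So for $d=2$ the classes of curves are spanned by Chern classes of line bundles over $W$. These lie in $F^1$ and satisfy $\varphi v=pv$ \cite[\S3]{BO}.
\end{enumerate}

Write $H(B)$ for $H_0(B)$ over $k$. A \emph{child} of a chamber $A$ is a chamber $B$ with $pA\le B\le pA+(p-1)Y$. Equivalently, the cell of $B$ lies in $p$ times the cell of $A$. By \eqref{qis}, the natural map $\iota_B\colon H(pA)\to H(B)$ is an isomorphism for every divisor $B$ in this range. The same holds over $W/p^2$.

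A \emph{test} is a family of linear maps $\psi_B$ from $H_a(B)$ to a cohomology group of a perfect complex of $R[a]$-modules, one for each chamber $B$. We require $\psi_B$ to be functorial in the $R[a]$-algebra of coefficients, with kernels compatible with \eqref{shift}. The maps $\xi_B$ form a test. A test is \emph{separating} if $\bigcap_B\ker\psi_B=0$ in $\sH$.

\begin{lem}\label{special}
Let $\psi$ be a separating test and let $p$ be large. If $A$ is a chamber and $w\in H(pA)$ satisfies $\psi_B\iota_Bw=0$ for every child $B$ of $A$, then $w=0$.
\end{lem}

\begin{proof}
Finitely many chambers $B_1,\dots,B_J$ already give zero intersection in $\sH$. Let $B_0$ be their minimum. The map $(\psi_{B_1},\dots,\psi_{B_J})$ is injective on $H_a(B_0)$ over $\K$. By generic freeness there is a nonzero $\Delta\in R[a]$ such that it is injective at every field-valued point where $\Delta\ne0$. We may assume that some coefficient of $\Delta$ is a unit of $R$.

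Every cell contains a cube of some fixed size. Hence there is a cube of side $\kappa p$, with $0<\kappa<1$ independent of $A$ and $p$, whose integer points $\lambda$ satisfy
$$pA\le B_i+\dv f^\lambda\le pA+(p-1)Y\qquad(0\le i\le J).$$
When $\kappa p>\deg\Delta+1$, one such $\lambda$ has $\Delta(-\lambda)\neq0$ in $k$. By \eqref{shift}, the image of $w$ in $H(B_0+\dv f^\lambda)$ vanishes, and so $w=0$.
\end{proof}

One case below needs constant coefficients. Let $\sV$ be a finite free $W$-module with a direct summand $\sV^1$ and a $\sigma$-linear map $\varphi$ such that $\varphi\sV^1\subset p\sV$. In the other cases $\sV=W$, $\sV^1=0$ and $\varphi=\sigma$. On $\sV\otimes H_y$ use $\varphi\otimes\varphi$, and put $F^1=\sV^1\otimes H_y+\sV\otimes F^1H_y$. Then $\varphi_1=\varphi/p$ maps $F^1$ into $\sV\otimes H_{py}$.

Let $x$ lie in a cell and have order $n$ prime to $p$. A \emph{Tate space} is a $\mu_n^r$-stable subspace
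$$T=\bigoplus_yT_y\ \subset\ \bigoplus_y\sV\otimes H_y[1/p]$$
spanned by vectors of $F^1$ that are fixed by $\varphi_1$. Here $y$ runs over the unit multiples of $x$ modulo $\Z^r$. Let $M_y$ be the reduction modulo $p$ of the saturated lattice $T_y\cap(\sV\otimes H_y)$. For $y\in p\Z_{(p)}^r$ this is a subspace of $\sV\otimes H(\fl y)$. For a set $\cG=\cG_c(x)$ and a chamber $A$, put
$$S_j(A)=\sum_{y\in\cG,\ \fl{p^jy}=A}M_{p^jy}\ \subset\ \sV\otimes H(A)\qquad(j\ge2).$$

\begin{lem}\label{digits}
Fix $p$, $\sV$ and $e\ge1$. There is $\delta>0$ with the following property. Suppose that $\cG$ is $\delta$-dense and that $T$ is a Tate space with $T_y\neq0$ for all $y\in\cG$. Then there are $y\in\cG$ and $j\ge2$ such that, for $j<i\le j+e$ and $A=\fl{p^{i-1}y}$, every element of $M_{p^iy}$ comes from some $w\in\sV\otimes H(pA)$ satisfying
$$\iota_Bw\in S_i(B)\quad\text{for every child $B$ of $A$.}$$
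Moreover, $\varphi_1$ induces bijections $M_y\to M_{py}$, so all these spaces are nonzero.
\end{lem}

\begin{proof}
The saturated lattice of $T$ lies in $F^1$, so $\varphi_1$ maps it into itself. Since $T$ is spanned by fixed vectors, $\varphi_1$ maps some lattice of $T$ onto itself, and therefore preserves the volume of every lattice. Thus it is bijective on the saturated lattice. This proves the last assertion.

Now let $y\in p^2\Z_{(p)}^r$ lie in a cell, and put $A=\fl y$ and $B=\fl{py}$. Modulo $p^2$, the crystal $\mathcal L_y$ is $(\cO(A),d)$ and the morphism \eqref{frob} is $u\mapsto\tilde F(u)$. So $\varphi$ modulo $p^2$ factors as
$$\sV\otimes H_0(A)\longrightarrow\sV\otimes H_0(pA)\longrightarrow\sV\otimes H_0(B)\qquad(\text{coefficients in }W/p^2).$$
The first map depends only on $A$, and the second is the natural isomorphism. By (F1) these modules are free and $F^1$ is a direct summand. Dividing the first map by $p$ on $F^1$ therefore gives a $\sigma$-linear map
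$$\Phi_A\colon F^1(\sV\otimes H(A))\to\sV\otimes H(pA)$$
that depends only on $A$ and satisfies $M_{py}=\iota_B\Phi_AM_y$. Consequently
\begin{equation}\label{mono}
S_{j+1}(B)\subset\iota_B\Phi_AS_j(A)\qquad\text{for every child $B$ of $A$.}
\end{equation}
In particular, the dimension cannot increase on passing to a child.

Let $b$ bound $\dim(\sV\otimes H(A))$ over all chambers. Choose $\delta$ so small that $p^{-j}$ times any cell contains a ball of radius $\delta$, for all $j\le2+e(b+1)$. Then $S_j(A)\neq0$ for these $j$ and all chambers $A$.

Start with any chamber at level $j=2$. Whenever a descendant within $e$ generations has a space of smaller dimension, move to it. After fewer than $b$ moves we reach a pair $(j,A_0)$ all of whose descendants within $e$ generations have spaces of the same dimension. For $A_0$ and its descendants within $e-1$ generations, \eqref{mono} is then an equality for every child. Take any $y\in\cG$ with $\fl{p^jy}=A_0$. Each element of $M_{p^iy}$ comes from an element $w$ of $\Phi_AS_{i-1}(A)$, and this $w$ has the required property.
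\end{proof}

Combining the last two lemmas, with $\sV=W$ and $e=1$, gives the following principle.
\begin{quote}
$(\star)$ Let $\psi$ be a separating test and let $p$ be large. There is $\delta>0$ such that no Tate space killed by $\psi$ has $T_y\neq0$ for all $y$ in a $\delta$-dense set $\cG_c(x)$.
\end{quote}
Here we use that the targets of our tests are free over $W$, so that $\psi$ kills the spaces $M_y$. The remaining three lemmas produce separating tests. They take place in characteristic zero.

\begin{lem}\label{const}
Let $X=C$ be a curve with all points of $Y$ active. Then the test $\xi$ is separating.
\end{lem}

\begin{proof}
Choose a function $t$, some power of which is an $f^\lambda$, that has a zero or pole at every point of $Y$ and is not a proper power. Let $w\in\bigcap\ker\xi_B$. For each chamber $B=\fl{u\dv t}$ with $u\in\R$, the class $w$ is represented by a form $\eta_B\in H^0(\Omega^1(\log Y)(B))$. Write its trace along $t\colon C\to\mathbb P^1$ as $\gamma(t)\,dt/t$. Then $\gamma$ is a Laurent polynomial with $\ord_0\gamma\ge-u$ and $\ord_\infty\gamma\ge u$. Since $u\notin\Z$, the trace is zero.

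Let $B$ and $B'$ be consecutive chambers on this line, separated at $u=u_0$. Then $\max(B,B')=\fl{u_0\dv t}$, and $\eta_B-\eta_{B'}=\nabla_av$ for a global section $v$ of $\cO(\fl{u_0\dv t})$. This divisor has degree at most $0$. So $v=0$ unless $u_0\in\Z$, in which case $v=\beta t^{-u_0}$ with $\beta\in\K$. The norm of each $f_i$ is a monomial in $t$, and these monomials are not all constant. Hence the trace of $\nabla_at^{-u_0}$ is $t^{-u_0}dt/t$ times a nonconstant affine function of $a$. This forces $\beta=0$.

Thus all the $\eta_B$ coincide. Letting $u\to\pm\infty$ shows that this form vanishes to infinite order on $Y$, so it is zero.
\end{proof}

\begin{lem}\label{manin}
Let $X=C$ be a curve. Let $(V,\nabla)$ be the canonical extension of a complex direct summand of a polarized variation of Hodge structure of weight one on $C\setminus Y$, with unipotent local monodromy. Let $V^1\subset V$ be its Hodge bundle, and put $V^0=V/V^1$ and $\Omega=\Omega^1_C(\log Y)$. Suppose that the local system has no nonzero unitary subsystem. Then, over $\K$, the maps
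$$\xi_B\colon\HH^1\bigl(V(B)\xrightarrow{\nabla_a}V\otimes\Omega(B)\bigr)\to H^1(V^0(B))$$
for the chambers $B$ have no common nonzero kernel vector.
\end{lem}

\begin{proof}
As before, the groups on the left are identified for all divisors $B$. The associated Higgs bundle is polystable of degree zero \cite{Si}. A line subbundle of $V^0$ of degree at least $0$ would be a direct summand with zero Higgs field, and would give a unitary subsystem. Hence
\begin{equation}\label{neg}
H^0(V^0(B))=0\qquad\text{if }\deg B\le0.
\end{equation}

Choose $v\in\R^r$ with $\sum_s|v(s)|=1$, and choose $y$ so that all the $B_i=\fl{y+iv}$, $i\ge0$, are chambers. Put $B_i'=\min(B_0,\dots,B_i)$. Since $\sum_sv(s)=\sum_sy(s)=0$, we have
$$\deg\max(B_i',B_{i+1})\le\deg\max(B_i,B_{i+1})\le\tfrac12,\qquad\deg B_i'\le-\tfrac i2.$$
Degrees are integers, so \eqref{neg} and the Mayer--Vietoris sequence show that $H^1(V^0(B'_{i+1}))$ injects into $H^1(V^0(B_i'))\oplus H^1(V^0(B_{i+1}))$. By induction, a common kernel vector is killed by $\xi_{B_i'}$ for every $i$. It therefore suffices to prove that
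\begin{equation}\label{van}
\HH^1\bigl(V^1(B)\xrightarrow{\nabla_a}V\otimes\Omega(B)\bigr)=0\qquad\text{if }\deg B\ll0.
\end{equation}

At the generic point of $C$, put $E_0=V^1$ and $E_{i+1}=\{u\in E_i:\nabla_au\in E_i\otimes\Omega\}$. These subspaces do not depend on $a$. They eventually vanish, because the polarization would be definite on a flat subbundle of $V^1$. The map from $E_i/E_{i+1}$ to $(V/E_i)\otimes\Omega$ induced by $\nabla_a$ is linear and injective. So there are linear maps $l_i\colon V\otimes\Omega\to E_i$ with $l_i\nabla_au\equiv u\pmod{E_{i+1}}$ for $u\in E_i$. Given $\eta=\eta_0$, put $\eta_{i+1}=\eta_i-\nabla_al_i\eta_i$ and $\mathcal D\eta=\sum_il_i\eta_i$. Then $\mathcal D\nabla_a$ is the identity on $V^1$. In particular $\nabla_a$ is injective on $V^1$, and the group in \eqref{van} is $H^0$ of the cokernel sheaf $\mathcal Q$.

The operator $1-\nabla_a\mathcal D$ defines a map $\mathcal Q\to V\otimes\Omega(B+\Sigma)$, where $\Sigma$ is an effective divisor on $C$ independent of $B$. We claim that this map is injective. Suppose that a local section $\eta$ of $V\otimes\Omega(B)$ equals $\nabla_au$, where $u=\mathcal D\eta$. If $u$ had a pole of order $m>0$ relative to $V(B)$ at some point, then $\nabla_au$ would have a pole relative to $V\otimes\Omega(B)$. Indeed, the leading coefficient is multiplied by a nilpotent operator plus the nonzero scalar $a(s)-B(s)-m$, which is simply $-m$ away from the active points. So $u\in V^1(B)$, proving the claim. Since $V\otimes\Omega(B+\Sigma)$ has no sections for $\deg B\ll0$, \eqref{van} follows.
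\end{proof}

For the last lemma let $d=2$. Suppose that all components of $Y$ are active, and that $f=(f_1,\dots,f_r)\colon X^\circ\to\Gm^r$ is proper and generically finite. Suppose also that a finite group $G$ acts on $(X,Y)$ with $\C(X)^G=\C(f_1,\dots,f_r)$, and that the curves $E_1,\dots,E_m\subset X^\circ$ contracted by $f$ are smooth. The $f_i$ are constant on each $E_j$, so restriction gives
$$\res\colon H_a(B)\to\bigoplus_jH^2_{dR}(E_j).$$
The Gysin classes of the $E_j$ lie in $F^1$. Their intersection matrix is negative definite, so they span a complement to $\ker\res$. For an irreducible character $\chi$ of $G$, let $\varepsilon_\chi$ be its central idempotent.

\begin{lem}\label{mellin}
The dimension of $\varepsilon_\chi\ker\res\subset H_a(B)$ is the same for all chambers $B$ and all $a$. If $\varepsilon_\chi H^2(X,\cO(B))\ne0$ for some chamber $B$, then the test $(\xi,\,1-\varepsilon_\chi,\,\res)$ is separating.
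\end{lem}

\begin{proof}
Let $y$ be a rational point in the cell of $B$. The monodromy of $L_y$ is nontrivial around every $Y_s$, so its cohomology equals its compactly supported cohomology. The map $f$ is proper and semismall, and $\Gm^r$ is affine. Artin vanishing and duality therefore give $H^i(X^\circ,L_y)=0$ for $i\ne2$. By degeneration, $H^i(\Omega^j(\log Y)(B))=0$ unless $i+j=2$. It follows that $\xi_B$ is surjective for every $a$, and that $\dim\varepsilon_\chi H_a(B)=\dim\varepsilon_\chi\sH$. This proves the first assertion.

By the decomposition theorem for semismall maps \cite{dCM}, the $D$-module $f_+\cO$ is a direct sum $\bigoplus_\chi\mathcal P_\chi\oplus\mathcal E$. Here $\mathcal E$ is supported at points and accounts for the classes of the $E_j$. The summand $\mathcal P_\chi$ is the intermediate extension of the $\chi$-isotypic part of the generic local system. It is a simple $G$-equivariant $D$-module, where $G$ acts trivially on $\Gm^r$.

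Let $t_i$ be the coordinates on $\Gm^r$, and put $\theta_i=t_i\partial/\partial t_i$. Computing twisted de Rham cohomology by the Koszul complex gives
$$\varepsilon_\chi\ker\res\ \cong\ \K\otimes_{\C[\theta]}\Gamma(\Gm^r,\mathcal P_\chi),\qquad a_i=-\theta_i.$$
Under this isomorphism $t^\lambda$ acts by the semilinear automorphism of $\sH$ coming from \eqref{shift}. Consider a nonzero $\K$-subspace stable under $G$ and all the $t^\lambda$. It meets the image of $\Gamma(\mathcal P_\chi)$ in a nonzero submodule, so by simplicity it is the whole space.

The common kernel of our test is such a stable subspace, since the $t^\lambda$ permute the subspaces $\ker\xi_B$. It is not the whole space, because some $\xi_B$ maps $\varepsilon_\chi\ker\res$ onto the nonzero space $\varepsilon_\chi H^2(\cO(B))\otimes\K$. So it is zero.
\end{proof}

\section{Proof of Theorem~\ref{generic}}

We may replace $U$ by any smooth surface with a dominant generically finite rational map to $U$. Indeed, after removing curves this map is finite \'etale, and pull-back is injective.

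We may also replace the $f_i$ by a basis of the saturation of the group they generate in $\C(U)^*/\C^*$. This replaces $x$ by its image under an integer matrix of full row rank. That preserves genericity, up to changing $Q$, and can only reduce the order. So we assume that the $f_i$ are independent modulo constants and that all Kummer covers are connected. If all the $f_i$ are constant, every $L_x$ is trivial, and we take for $Z$ a curve whose components span $\NS(U,\C)$.

Below there are finitely many summands to treat, each with a number field attached. We take $p$ to be any large prime that splits completely in all these fields. We take $Q$ large enough that $x$ lies in a cell and that Lemma~\ref{fourier} applies with the relevant $c$ and $\delta$.

\textit{Case 1. The image of $f$ is a curve.}

After a base change we have a semistable fibration $\pi\colon X\to C$ with connected fibres and a section, such that the $f_i$ are functions on $C$. Let $D\subset C$ contain their zeros and poles and the critical values of $\pi$, and put $Y=\pi^{-1}(D)$. We may assume that the Jacobian $J$ of the generic fibre is isogenous to a product of geometrically simple abelian varieties, each of them constant or non-isotrivial.

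Let $C_n$ be the Kummer cover of $C$, and let $C_n^\circ$ and $X_n^\circ$ be the parts over $C\setminus D$. Divisors of degree zero on the fibres define a homomorphism
$$\mathrm{cl}\colon J(\C(C_n))\to H^1(C_n^\circ,R^1\pi_*\Q)\subset H^2(X_n^\circ,\Q).$$
Up to sign this is the connecting map of the exponential sequence, so it commutes with $\End J$. Its image and the section span the classes of curves. Take $Z$ to be the section. It remains to show, for each simple factor $\cA$, that $\mathrm{cl}(\cA(\C(C_n)))\otimes\C$ has zero $x$-part.

\textit{Subcase 1. $\cA$ is non-isotrivial.}

Let $\sF$ be the centre of the endomorphism algebra of the rational local system of $\cA$. By \cite[4.2.8, 4.4.3]{De} it lies in the division algebra $\End(\cA)\otimes\Q$, so it is a number field. Its embeddings $\tau$ index the isotypic components of the complex local system. Some component is not unitary, since otherwise the monodromy would be finite and $\cA$ would be isotrivial. Fix such a $\tau$, and let $\varepsilon\in\End(J)\otimes\C$ be the idempotent cutting out this component. The component has no nonzero unitary subsystem. Since $p$ is large and splits in $\sF$, we have $\varepsilon\in\End(J)\otimes\Z_p$.

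Let $V_X$ be the logarithmic Gauss--Manin bundle of $\pi$ in degree one. A chamber, viewed on $C$, satisfies $-\deg D<\deg B<0$. Hence $H^0(\cO_C(B))$ and $H^1(\Omega^1_C(\log D)(B))$ vanish. The Leray spectral sequence \cite{KO} then gives, for all coefficients,
$$H_a(B)=\HH^1\bigl(C,\ V_X(B)\to V_X\otimes\Omega^1_C(\log D)(B)\bigr),$$
compatibly with $\xi_B$. So $\varepsilon$ acts on $H_a(B)$. By Lemma~\ref{manin} applied to $\varepsilon V_X$, the test $(\xi,1-\varepsilon)$ is separating.

Let $T$ be the span of $\varepsilon\,\mathrm{cl}(J(\C(C_n)))$, projected to the unit multiples of $x$. This projection is defined over $\Q$, so $T$ is spanned by $\Q_p$-linear combinations of classes of curves. By (F3) it is a Tate space, and it is killed by our test. If the $x$-part in question were nonzero, Lemma~\ref{conj} would give $T_y\ne0$ for all $y\in\cG_c(g_0x)$. This contradicts Lemma~\ref{fourier} and $(\star)$.

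\textit{Subcase 2. $\cA$ is constant, of dimension $q$.}

The map $\mathrm{cl}$ kills the divisible group $\cA(\C)$. So it suffices to show that $\mathcal M=\Hom(\Jac C_n,\cA)\otimes\Q$ has zero $x$-part. Suppose not. We now apply Section~3 to the curve $C$, with $Y$ the set of active points.

Let $\mathcal B=\End(\cA)\otimes\Q$, with centre $\sF$. Choose $\tau$ so that the $\tau$-component of $H^1(\cA,\C)$ contains a nonzero holomorphic form $\omega$. By Lemma~\ref{conj}, the $y$-part of $\mathcal M\otimes_{\sF,\tau}\C$ is nonzero for all $y\in\cG=\cG_c(g_0x)$. By Poincar\'e reducibility, $H^1(\cA)\otimes_{\mathcal B}\mathcal M$ injects into $H^1(C_n)$. Since $\mathcal B\otimes_{\sF,\tau}\C$ is a matrix algebra, each of these $y$-parts contains an element $u$ with $u^*\omega\ne0$.

Let $\tilde\sV=H^1_{dR}(\cA/W)^\vee(-1)$, the first de Rham cohomology of the dual abelian scheme. Write $\tilde\sV=\tilde\sV^1\oplus\sV^0$, where $\tilde\sV^1$ is the Hodge submodule. Both abelian varieties have good reduction, so the homomorphisms $u$ are defined over $W$. The maps $u^*$ respect Frobenius and the Hodge filtration. They therefore span a Tate space $\tilde T$ with coefficients $\tilde\sV$. We have just shown that $\tilde T_y$ has nonzero projection to $\sV^0\otimes H_y[1/p]$ for every $y\in\cG$.

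We now change the lattice. On $\tilde\sV^1$ write $\varphi/p=\alpha+\gamma$, with $\alpha$ valued in $\tilde\sV^1$ and $\gamma$ valued in $\sV^0$. Put
$$\sL=\{v\in\tilde\sV^1[1/p]:\gamma\alpha^iv\in\sV^0\text{ for all }i\ge0\},\qquad\sL_\infty=\bigcap_{i\ge0}\ker\gamma\alpha^i\subset\sL.$$
Then $\sV^1=\sL/\sL_\infty$ is finite free, $\varphi$ preserves $\sV=\sV^1\oplus\sV^0$, and $\varphi\sV^1\subset p\sV$. If all the $\gamma\alpha^iv$ are divisible by $p$, then $v\in p\sL$. The successive intersections of these kernels stabilize within $q$ steps, so
\begin{equation}\label{kill}
\bigcap_{i<q}\ker\gamma\alpha^i=0\qquad\text{on }\sV^1/p.
\end{equation}
The image $T$ of $\tilde T$ is a Tate space with coefficients $\sV$, and $T_y\neq0$ for all $y\in\cG$.

Apply Lemma~\ref{digits} with $e=q+1$. Each $w$ that it provides has $\iota_Bw\in F^1$ for all children $B$. By Lemmas~\ref{special} and~\ref{const}, the $\sV^0$-component of $w$ vanishes. We thus obtain nonzero vectors $v_0,\dots,v_q$ modulo $p$, with $v_{i+1}=\varphi_1v_i$, all having zero $\sV^0$-component. On such vectors $\varphi_1=(\alpha+\gamma)\otimes\varphi$. Hence
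$$v_i=(\alpha^i\otimes\varphi^i)v_0\quad(i\le q),\qquad(\gamma\alpha^i\otimes\varphi^{i+1})v_0=0\quad(i<q).$$
Reduce the second tensor factor of $v_0$ modulo $\ker\varphi^q$. The result lies in $\ker\gamma\alpha^i$ tensored with that quotient for every $i<q$, so it vanishes by \eqref{kill}. Then $v_q=0$, a contradiction. This completes Case~1.

\textit{Case 2. The image of $f$ is a surface.}

Pass to a Galois closure over $\C(f_1,\dots,f_r)$, and take an equivariant smooth model $X$ mapping to $(\mathbb P^1)^r$. Let $Y$ be the preimage of the boundary of $\Gm^r$. After equivariant blow-ups we are in the situation of Lemma~\ref{mellin}. Take $Z=\bigcup E_j$. We must show that $\NS(X^\circ,L_x)\cap\ker\res=0$. We treat each Galois conjugacy class $[\chi]$ of characters of $G$ separately.

Suppose first that some $\chi$ in the class has $\varepsilon_\chi H^2(\cO(B))\ne0$ for some chamber $B$. Since $p$ is large and splits in the character field of $\chi$, we have $\varepsilon_\chi\in\Z_p[G]$. Take the classes of curves in the $n$-th cover that restrict to zero on the preimages of the $E_j$. Apply $\varepsilon_\chi$, and project to the unit multiples of $x$. By (F3) this gives a Tate space, which is killed by the separating test of Lemma~\ref{mellin}. Apply Lemma~\ref{conj} to the character field, and then Lemma~\ref{fourier} and $(\star)$. They show that $\NS(X^\circ,L_x)\cap\ker\res$ has no component in $[\chi]$.

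Suppose instead that $\varepsilon_\chi H^2(\cO(B))=0$ for all $\chi$ in the class and all chambers. We show that $\varepsilon_\chi\ker\res=0$. Let $y$ be a rational point of a cell. The $[\chi]$-part of $\bigoplus_gH^2(X^\circ,L_{gy})$, with $g$ running over the units, is a pure rational Hodge structure of weight two with $h^{0,2}=0$. By the Lefschetz theorem on $(1,1)$-classes it is spanned by curves. By the first assertion of Lemma~\ref{mellin}, it now suffices to find one such $y$ for which $\NS(X^\circ,L_y)$ is spanned by the $E_j$.

Let $\Gamma$ be a component of a fibre of $f_1\colon X^\circ\to\Gm$, other than an $E_j$. Some $f_i$ is nonconstant on $\Gamma$. So the normalization of $\Gamma$ has a puncture $P$ at which the vector $(\ord_Pf_i)_i$ is nonzero. This vector is bounded independently of $\Gamma$, by the intersection numbers of a fibre of $f_1$ with the fibres of the $f_i$. Hence we can choose a rational point $x'$ of a cell, of order $m'$ say, such that $L_{x'}$ is nontrivial on the normalization of every such $\Gamma$.

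Apply Case~1 to the $m'$-th Kummer cover of $X^\circ$, on which $L_{x'}$ becomes trivial, with the single unit $f_1$. It gives a curve $Z'\subset X^\circ$ and infinitely many $u\in\Q/\Z$ such that, for $y=x'+(u,0,\dots,0)$, the space $\NS(X^\circ,L_y)$ is spanned by components of $Z'$. On the components $\Gamma$ considered above, $L_y\cong L_{x'}$ is nontrivial. On a component where $f_1$ is nonconstant, $L_y$ is nontrivial for all but finitely many $u$. Also $y$ lies in a cell for all but finitely many $u$. For any remaining $u$, only the $E_j$ contribute, as required. \qed

\section{Proof of Theorem~\ref{main}}

We first prove, by induction on $r$, the following statement. For every smooth surface $U$ with $r$ units and every $\epsilon>0$, there are a curve $Z$ and an integer $N$ with $\sum_{p\mid N}1/p<\epsilon$ such that
\begin{equation}\label{all}
\NS(U\setminus Z,L_x)=0\qquad\text{for all $x$ of order prime to $N$.}
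\end{equation}
For $r=0$ this holds because $\NS(U,\C)$ is finite-dimensional. For $r\ge1$, Theorem~\ref{generic} with a prime $p>2/\epsilon$ gives \eqref{all} for all $Q$-generic $x$. The other $x$ lie in finitely many cosets $x_0+S$, where $x_0$ is torsion and $S\subset\R^r/\Z^r$ is a subtorus of dimension $r-1$.

Fix such a coset, and let $m$ be the order of $x_0$. For $x=x_0+s$, the pull-back of $L_x$ to $U_m$ is $L_s$. Apply the induction hypothesis to each component of $U_m$, with the $r-1$ monomials in the $f_i$ that parametrize $S$. Use a value of $\epsilon$ so small that the resulting integers are prime to $m$, and that all cosets together contribute less than $\epsilon/2$ to the sum of reciprocals. If the order of $x$ is prime to these integers, then so is the order of $s$. Now add the images of the resulting curves to $Z$, and let $N$ be the product of $p$ and all these integers. This proves \eqref{all}.

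Return to the notation of the introduction. Replace $Z$ by the union of its closure with $Y$, and put $U'=X\setminus Z$. Let $(n,N)=1$. Since $X_n$ is a rational homology manifold, the kernel of $H^2(X_n,\Q)\to H^2(U_n',\Q)$ is spanned by the components of the preimage of $Z$. By \eqref{all}, this kernel is all of $\NS(X_n)$. This proves (1).

For (2), let $X^x$ be the complement in $X$ of those components of $Y$ around which $L_x$ has nontrivial monodromy. The $x$-part of $H^2(X_n,\C)$ is $H^2(X^x,L_x)$. Therefore
$$\rho(X_n)=\sum_{x\in\frac1n\Z^r/\Z^r}\nu(x),\qquad\nu(x)=\dim\ker\bigl(H^2(X^x,L_x)\to H^2(U',L_x)\bigr).$$
View $x$ as a torsion point of the complex torus of characters. On any torsion coset $S$ of a subtorus, $X^x$ is independent of $x$ outside finitely many proper torsion cosets. The cohomology groups and the map between them are then computed by finite complexes of free modules over the coordinate ring of $S$. So $\nu$ is constant on the torsion points of a nonempty Zariski open subset of $S$. By Laurent's theorem \cite{La}, the torsion points of a proper closed subset of $S$ lie in finitely many proper torsion cosets.

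By induction on $\dim S$ and inclusion--exclusion, $\nu=\sum_ic_i\mathbf 1_{S_i}$ on torsion points, for finitely many torsion cosets $S_i$ and integers $c_i$. Let $d_i=\dim S_i$, and let $m_i$ be the order of $S_i$ modulo its subtorus. Then $S_i$ contains $n^{d_i}$ points of order dividing $n$ if $m_i\mid n$, and none otherwise. This proves (2). \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
For a large prime $\ell$, only the terms with $m_i=1$ contribute. For powers of a fixed $\ell$, take $\epsilon<1/\ell$, so that $\ell\nmid N$. The set of $m_i$ dividing $\ell^j$ is then independent of $j$ for large $j$. Finally, taking $\epsilon$ successively smaller gives $k+1$ pairwise coprime integers $N$. Every $n$ with at most $k$ distinct prime factors is coprime to one of them. The union of the corresponding curves satisfies (1) for all such $n$, and (2) follows as above.
\end{proof}

\end{document}
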